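\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\M}{\mathbb M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bn}{\mathbf n}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ft}{\widehat}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Small-mass limit of the sine-Gordon model]
{Smoluchowski--Kramers approximation for the sine-Gordon model
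in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the damped sine-Gordon wave equation on the two-dimensional torus with mass
$\eps^2$, forced by a space-time white noise with frequency cutoff $N$ and started from the
free field. For $\beta^2<6\pi$ we remove the cutoff for every $\eps$, and we prove that the
resulting solutions converge as $\eps\to0$, on arbitrarily long time intervals, to the
parabolic sine-Gordon dynamics. The approximation was known for $\beta^2<2\pi$, and the wave
dynamics had been constructed up to $\beta^2\approx2.046\pi$. For $6\pi\le\beta^2<8\pi$ we
prove the same convergence in the joint limit, provided that $\eps\le N^{-\theta}$ with
$\theta>\frac{\beta^2}{2\pi}-3$. Beyond either threshold the first Picard iterate diverges.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Smoluchowski--Kramers approximation}
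Let $\xi$ be a space-time white noise on $\R_+\times\T^2$, where $\T^2=(\R/2\pi\mathbb Z)^2$.
Given $\eps\in[0,1]$, $\beta>0$ and $\gamma\in\R$, we study a renormalized version of
\begin{equation}\label{SG}
\eps^2\dt^2u+\dt u+(1-\Delta)u+\gamma\sin(\beta u)=\sqrt2\,\xi .
\end{equation}
This is the hyperbolic sine-Gordon model when $\eps>0$ and the parabolic one when $\eps=0$.
The Smoluchowski--Kramers approximation asserts that the former converges to the latter as
$\eps\to0$. For equations that need no renormalization, such results go back to Cerrai and
Freidlin \cite{CF}. Singular polynomial models were treated in \cite{FHI,Z1,CLL}, and Zine
\cite{Z1} proved the approximation for \eqref{SG} when $\beta^2<2\pi$.

The parabolic equation is understood far beyond this range. It is locally well-posed in the
whole subcritical regime $\beta^2<8\pi$ \cite{HS,CHS}, and globally for $\beta^2<6\pi$
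\cite{BC}. The obstacle is the wave equation. Its dynamics at equilibrium was constructed for
$\beta^2<2\pi$ by Oh, Robert, Sosoe and Wang \cite{ORSW2}. Zine \cite{Z2} extended this to
$\beta^2\approx2.046\pi$ and identified $6\pi$ as a critical threshold. This is the largest
range that we know of; see also the account in \cite{BDL}. (The result of \cite{ORSW1} holds for
all $\beta$, but it concerns deterministic data and short times, during which the variance of
the field is still small.)

The following computation shows what to expect. Put $a=\beta^2/4\pi$. At frequency $K$, the
renormalized nonlinearity has size $K^a$. It is correlated over distances $K^{-1}$ and times
$\max(K^{-2},\eps K^{-1})$. Hence it contributes
\begin{equation}\label{heur}
\max\big(K^{2a-4},\ \eps K^{2a-3}\big)
\end{equation}
to the variance of a space-time average. The first quantity is summable for $\beta^2<8\pi$. The
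second is summable for $\beta^2<6\pi$, and otherwise it is small only if the frequency cutoff is
not too large in terms of $\eps$. We prove that, up to endpoints, there is no other obstruction.

\subsection{Results and outline of the approach}
Let $X_0$ be the Gaussian free field with covariance $(1-\Delta)^{-1}$ and let $X_1$ be a
spatial white noise, with $X_0,X_1,\xi$ independent. The solution $\Psi_\eps$ to \eqref{SG} with
$\gamma=0$ and data $(X_0,\eps^{-1}X_1)$ is stationary. Here and below, the second datum is
dropped when $\eps=0$. For dyadic $N$, let $\bP_N$ be the smooth frequency cutoff defined in
Section~\ref{S2}, and set
\[
\gamma_N=\exp\Big(\tfrac{\beta^2}2\,\E\big[\bP_NX_0(x)^2\big]\Big)\sim N^a .
\]
Fix $\phi_0,\phi_1\in H^6(\T^2)$, and let $u_{\eps,N}$ be the global solution to
\begin{equation}\label{SGN}
\begin{cases}
\eps^2\dt^2u+\dt u+(1-\Delta)u+\gamma\gamma_N\sin(\beta u)=\sqrt2\,\bP_N\xi,\\
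(u,\dt u)|_{t=0}=(\bP_NX_0+\phi_0,\ \eps^{-1}\bP_NX_1+\phi_1).
\end{cases}
\end{equation}

Our first result removes the cutoff first and then sends $\eps$ to zero.

\begin{theorem}\label{T1}
Let $0<\beta^2<6\pi$ and $s>0$.

\textup{(i)} For each $\eps\in[0,1]$ there are a random time $T_\eps\in(0,\infty]$ and a process
$u_\eps\in C([0,T_\eps);H^{-s})$ such that, for every $T>0$,
\[
\ind_{\{T_\eps>T\}}\|u_{\eps,N}-u_\eps\|_{C([0,T];H^{-s})}\longrightarrow0
\quad\text{in probability as }N\to\infty .
\]
For every $p\ge1$ we have $\PP(T_\eps\le t)\les_pt^p$, uniformly in $\eps$.

\textup{(ii)} Almost surely $T_0=\infty$. For every $T>0$, as $\eps\to0$, we have
$\PP(T_\eps>T)\to1$ and $\ind_{\{T_\eps>T\}}\|u_\eps-u_0\|_{C([0,T];H^{-s})}\to0$ in probability.
\end{theorem}

The second result covers the whole subcritical regime.

\begin{theorem}\label{T2}
Let $0<\beta^2<8\pi$, and let $\theta\ge0$ satisfy $\theta>\frac{\beta^2}{2\pi}-3$. There is a
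process $u_0$ such that, for all $T,s>0$,
\[
u_{\eps,N}\longrightarrow u_0\quad\text{in probability in }C([0,T];H^{-s})
\]
as $\eps\to0$ and $N\to\infty$ subject to $0\le\eps\le N^{-\theta}$.
\end{theorem}

The value $\eps=0$ is allowed here. Thus $u_0$ is the renormalized parabolic solution, and it
does not depend on $\theta$. When $\beta^2<6\pi$ we can take $\theta=0$, so that no relation
between $\eps$ and $N$ is required. Both thresholds are forced by the first Picard iterate.

\begin{proposition}\label{Psharp}
Let $6\pi\le\beta^2<8\pi$, $\gamma\neq0$ and $\phi_0=\phi_1=0$. Let $v^{(1)}_{\eps,N}$ be the term
linear in $\gamma$ in $u_{\eps,N}$. There are $c,C>0$ such that, for all $\eps\in(0,1]$ and $N$,
\[
\E\Big[\Big(\int_{\T^2}v^{(1)}_{\eps,N}(1,x)\,dx\Big)^2\Big]
\ge c\,\eps\sum_{\substack{\eps^{-1}\le K\le N\\ K\text{ dyadic}}}K^{\frac{\beta^2}{2\pi}-3}-C .
\]
This diverges as $N\to\infty$ for fixed $\eps$. If $\beta^2>6\pi$, it diverges whenever
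$\eps N^{\frac{\beta^2}{2\pi}-3}\to\infty$.
\end{proposition}

The proof sums the perturbation series of the high-frequency part of the solution. It has three
steps.

First, we bound the moments of each term of the series. They are Coulomb gas integrals, which we
expand scale by scale in the spirit of \cite{BGN,NRS}, with an interpolation as in \cite{BK}.
Neutral clusters are renormalized by charge conjugation and spatial reflection. Such
cancellations are central in \cite{CHS}, and in \cite{Meyer,BRV} for the measure. Physical space
suits the Coulomb factors, but the wave propagator is singular on the light cone. We therefore
localize in physical space and estimate in the Wiener algebra, where this singularity costs only
logarithms.

Second, we deduce convergence of the whole series from finitely many of these bounds. We use
effective forces at a sequence of scales, as in \cite{Kup,Duch}. For waves, bounds that are
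uniform in a background of frequency $K$ lose a power of $K$ at each vertex. The loss is harmless
across a gap in frequency, a fact exploited in \cite{DNY,Z2}, but our equation has no gaps. We
create them by giving each dyadic piece of the propagator its own complex coefficient. We solve
the equation when these coefficients are very small on a sparse set of scales and large
elsewhere. Logarithmic convexity of the domain of convergence then fills the gaps.

Third, we compare the low frequencies with those of the parabolic solution.

\begin{remark}
The parabolic solution is bounded on $[0,T]$ by the comparison principle and the periodicity of
the sine; see Lemma~\ref{Lpar}. Sauer and Steele \cite{SS} use a comparison argument of this kind
for the generalized KPZ equation.
\end{remark}

\begin{remark}
We start from the free field and use a renormalization that is constant in time, as in
\cite{ORSW2,Z2}. The paper \cite{Z1} has rougher deterministic data, a time-dependent
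renormalization and almost sure convergence. We do not prove global existence for a fixed
$\eps>0$, and we do not treat the endpoint $\theta=\frac{\beta^2}{2\pi}-3$.
Proposition~\ref{Psharp} concerns the first iterate only, and does not describe $u_{\eps,N}$
beyond the thresholds.
\end{remark}

Section~\ref{S2} fixes the notation, and Section~\ref{S3} decomposes the propagator and the
covariance. The stochastic estimates and the proof of Proposition~\ref{Psharp} are in
Section~\ref{S4}. In Section~\ref{S5} we sum the series and prove the two theorems.

\section{Notations and preliminary lemmas}\label{S2}

\subsection{Notations}
We fix $\beta$ and $\theta$ as in Theorem~\ref{T2}, with $\theta=0$ for Theorem~\ref{T1}. The
pair $(\eps,N)$ is \emph{admissible} if $\eps N^\theta\le1$. We also fix $\delta_0>0$ with
\begin{equation}\label{d0}
\delta_0\le\min(\tfrac12,2-a),\qquad 2a-3+2\delta_0\le\theta ,
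\end{equation}
and a time $T\ge1$, and we put $\M=[0,T]\times\T^2$. Implicit constants may depend on these
parameters and on $\gamma,\phi_0,\phi_1$, but never on $\eps$ or $N$.

\smallskip\noindent$\bullet$ \textbf{Scales.}
The letters $K,J,D,L,N$ denote elements of $\{1,2,4,\dots\}$. We write $z=(t,x)$ and
$f(x)=(2\pi)^{-2}\sum_k\ft f(k)e^{\ii k\cdot x}$. Fix a smooth even $\chi:\R\to[0,1]$ that equals
$1$ on $[-1,1]$ and vanishes outside $(-2,2)$. Put $\chi_K(k)=\chi(\jb k/K)$, so that
$\chi_{1/2}=0$. The operator $\bP_N$ has symbol $\chi_N$. Define
\[
r_K=\max(K^{-1},\eps),\qquad \tau_K=K^{-1}r_K,\qquad
d(z)=|x|+\min(|t|^{1/2},|t|/\eps).
\]
The function $d$ is subadditive, and $d(z)\les K^{-1}$ means $|x|\les K^{-1}$ and
$|t|\les\tau_K$. A scale $K$ is \emph{parabolic} if $\eps K\le1$, and \emph{hyperbolic} otherwise.
We set $\omega_K=2$ in the first case and $\omega_K=1$ in the second. Then
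\begin{equation}\label{tau}
\tau_K\sim\prod_{2\le K'\le K}2^{-\omega_{K'}},\qquad
\frac{\tau_K}{\tau_{K'}}=\frac{K'}K\min(1,K'r_K)\quad\text{for }K'\le K .
\end{equation}
Let $\varsigma_{\ge1}=1$ and $\varsigma_{\ge D}(z)=\chi(D|x|)\chi(t/\tau_D)$ for $D\ge2$. Put
$\varsigma_D=\varsigma_{\ge D}-\varsigma_{\ge2D}$. On the support of $\varsigma_D$ we have
$d\sim D^{-1}$ if $D\ge2$, and $d\ges1$ if $D=1$.

\smallskip\noindent$\bullet$ \textbf{Function spaces.}
For a function on a torus, $\|f\|_\A$ is the sum of the moduli of its Fourier coefficients,
normalized so that $\|1\|_\A=1$. This norm is submultiplicative. On $\T^2$, the Cauchy--Schwarz
inequality gives, for every $K$,
\begin{equation}\label{wiener}
\|f\|_\A\les K\|f\|_{L^2}+K^{-1}\|\nabla^2f\|_{L^2}.
\end{equation}
For an integer $\ell\ge10$ to be chosen later and a complex function $\phi$ on $\M$, put
\[
\|\phi\|_K=\max_{j+|\alpha|\le\ell}\tau_K^jK^{-|\alpha|}
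\|\dt^j\partial_x^\alpha\phi\|_{L^\infty},\qquad B_K(R)=\{\phi:\|\phi\|_K\le R\}.
\]
These norms are non-increasing in $K$. We denote by $H^{-8}$ the dual of $H^8(\M)$.

\subsection{Deterministic estimates}
In the next lemma, all functions depend on $(x_v)_{v\in V}\in(\T^2)^V$ and are invariant under
simultaneous translation of the variables.

\begin{lemma}\label{Ltree}
Let $V$ be a finite set and $*\in V$. Start from the partition of $V$ into singletons, and merge
two blocks $S_l,S_l'$ at step $l=1,\dots,|V|-1$. Let $B_l$ depend only on the variables in
$S_l\cup S_l'$. Let $B_{l,k}$ be the part of its Fourier series in which the frequencies of the
variables in $S_l$ add up to $k$. Then, for every function $B$,
\[
\Big|\int B\prod_lB_l\prod_{v\ne*}dx_v\Big|\les\|B\|_\A\prod_l\sup_k\|B_{l,k}\|_\A .
\]
\end{lemma}

\begin{proof}
Write $\|U\|_*$ for the supremum of the Fourier coefficients of $U$. Then
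$\|UB\|_*\le\|U\|_*\|B\|_\A$. Let $U$ and $U'$ depend on the variables in $S_l$ and $S_l'$,
respectively. Each has total frequency zero, so only one value of $k$ contributes to a given
coefficient of $UU'B_l$. Hence $\|UU'B_l\|_*\le\|U\|_*\|U'\|_*\sup_k\|B_{l,k}\|_\A$, and we can
iterate. The integral is a constant multiple of the zeroth coefficient of $B\prod_lB_l$.
\end{proof}

\begin{lemma}\label{Lsup}
Let $\mathcal E$ be a bounded subset of a normed space. Suppose that each of its points is within
distance $\eta$ of a fixed subspace of dimension $\mathsf d$. Then there are
$e_1,\dots,e_{\mathsf d}\in\mathcal E$ such that every bounded linear functional $\Xi$ satisfies
\[
\sup_{e\in\mathcal E}|\Xi(e)|\le2\sum_i|\Xi(e_i)|+(2\mathsf d+1)\eta\|\Xi\|.
\]
\end{lemma}

\begin{proof}
Choose $\pi e$ in the subspace with $\|e-\pi e\|\le\eta$. Among the bases of the span of
$\pi\mathcal E$ that consist of vectors $\pi e_i$, take one whose determinant is at least half the
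supremum in modulus. By Cramer's rule, $\pi e=\sum c_i\pi e_i$ with $|c_i|\le2$.
\end{proof}

\section{Estimates on the deterministic objects}\label{S3}

Put $\mu=\jb k^2$. For $t\ge0$, let $\ft G(t,k)$ and $E(t,k)$ solve $\eps^2y''+y'+\mu y=0$ with
data $(0,\eps^{-2})$ and $(1,0)$, respectively. When $\eps=0$, both equal $e^{-\mu t}$. Extended
by zero to $t<0$, the kernel $G$ is the Green function of the linear equation. We have
$\dt E=-\mu\ft G$. The covariance $\Gamma(z-z')$ of $\bP_N\Psi_\eps$ is given by
\[
\ft\Gamma(t,k)=\chi_N^2\,\mu^{-1}E(|t|,k)=\chi_N^2\int_{|t|}^\infty\ft G(t',k)\,dt' .
\]
Let $\vartheta=(1-\chi)\ind_{\R_+}$, and define
\[
\ft G_{\le J}=\chi_J(k)\,\vartheta(t/\tau_J)\,\ft G,\qquad G_J=G_{\le J}-G_{\le J/2},\qquad
G_{\le1/2}=0 .
\]
For $K<N$ put $\Gamma_K(t)=\int_{|t|}^\infty G_K(t')dt'$. Put
$\Gamma_N=\Gamma-\sum_{K<N}\Gamma_K$, and $\Gamma_K=0$ for $K>N$. All these kernels are even in
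$x$.

We say that a real kernel $g$ belongs to $\mathcal G_J$ if it vanishes for $t<\tau_J$ and its
symbol, defined for $k\in\R^2$, is supported in $|k|\le2J$ and satisfies
\begin{equation}\label{Gclass}
|\dt^j\partial_k^\alpha\ft g(t,k)|\les_{j,\alpha}J^{-2}\tau_J^{-1-j}r_J^{|\alpha|}e^{-ct/r_J^2}.
\end{equation}
This class is stable under $\tau_J\dt$ and $J^{-1}\partial_x$.

\begin{proposition}\label{Plin}
We have $G_J\in\mathcal G_J$. The symbol of $\Gamma_K$ is supported in $|k|\le2K$ and satisfies
\begin{equation}\label{Gam1}
|\dt^j\partial_k^\alpha\ft\Gamma_K|\les K^{-2}\tau_K^{-j}r_K^{|\alpha|}e^{-c|t|/r_K^2},
\end{equation}
for all $j$ if $K<N$, and for $j\le1$ if $K=N$. Moreover, for $K\le N$,
\begin{equation}\label{Gam2}
|\Gamma_K(z)|\les\jb{Kd(z)}^{-\frac14},\quad |\Gamma_K(z)-\Gamma_K(0)|\les Kd(z),\quad
\sum_{K'\le K}\Gamma_{K'}(0)=\frac{\log K}{2\pi}+O(1).
\end{equation}
\end{proposition}

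By Poisson summation, it follows that for $g\in\mathcal G_K$, every space-time derivative
$\partial^\alpha$ and every $A>0$,
\begin{equation}\label{range}
|\Gamma_K(z)|+K^{-2-2|\alpha|}|\partial^\alpha g(z)|\les\jb{d(z)/r_K}^{-A}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{Plin}]
Let $\jb k\le2K$, and assume that $j=0$ or $t\ge\tau_K$. We claim that
\begin{align}
K^2\tau_K^{1+j}|\dt^j\partial_k^\alpha\ft G|&\les K^{-|\alpha|}
&&\text{if }t\le8\tau_K,\label{s1}\\
K^2\tau_K^{1+j}|\dt^j\partial_k^\alpha\ft G|+|\partial_k^\alpha E|
&\les r_K^{|\alpha|}e^{-ct/r_K^2}&&\text{if }\jb k\ge K/2.\label{s2}
\end{align}
If $\eps K\le10^{-2}$, then
\[
\ft G=\frac{e^{\lambda_+t}-e^{\lambda_-t}}{\sqrt{1-4\eps^2\mu}},\qquad
E=\frac{\lambda_+e^{\lambda_-t}-\lambda_-e^{\lambda_+t}}{\lambda_+-\lambda_-},
\]
where $\lambda_+\sim-\mu$ is a symbol of order two and $\lambda_-=-\eps^{-2}-\lambda_+$. Both
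claims follow, because $\eps^{-2j}e^{-t/2\eps^2}\les t^{-j}e^{-t/4\eps^2}$. If $\eps K>10^{-2}$,
we use the time variable $Kt/\eps$. Then $\ft G$ solves
\[
y''+(\eps K)^{-1}y'+\mu K^{-2}y=0,\qquad y(0)=0,\quad y'(0)=(\eps K)^{-1}.
\]
The coefficients are bounded and smooth in $k/K$, which gives \eqref{s1}. If also $\eps K\le100$
and $\jb k\ge K/2$, they lie in a compact subset of $(0,\infty)$, which gives \eqref{s2}. If
$\eps K>100$, then \eqref{s2} follows from
\begin{equation}\label{osc}
\ft G=e^{-t/2\eps^2}\,\frac{\sin\varpi t}{\eps^2\varpi},\quad
E=e^{-t/2\eps^2}\Big(\cos\varpi t+\frac{\sin\varpi t}{2\eps^2\varpi}\Big),\quad
\varpi=\frac{\sqrt{4\eps^2\mu-1}}{2\eps^2},
\end{equation}
since $\eps\varpi\sim|k|$ is a symbol of order one.

The symbol of $G_J$ is supported where $t\ge\tau_J$ and either $\jb k\ge J/2$ or $t\le8\tau_J$.
Hence $G_J\in\mathcal G_J$. Next, for $K<N$,
\[
\ft\Gamma_K=(\chi_K-\chi_{K/2})\,\mu^{-1}E(|t|)-R_K+R_{K/2},\qquad
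R_K=\chi_K\int_{|t|}^\infty\big(1-\vartheta(t'/\tau_K)\big)\ft G\,dt' .
\]
For $K=N$, we replace $\chi_K$ by $\chi_N^2$ and omit $R_K$. Also
$\dt\ft\Gamma_K=-\operatorname{sgn}(t)\ft G_K(|t|)$ for $K<N$. This proves \eqref{Gam1} and the
last two statements in \eqref{Gam2}.

The first statement in \eqref{Gam2} follows from \eqref{range} if $\eps K\le100$. For the terms
$R_K$ and $R_{K/2}$ it follows from \eqref{s1}. For the remaining term we use \eqref{osc} and
first work on $\R^2$. The symbol is radial, so the decay of the Bessel function gives the bound
$\jb{Kx}^{-1/2}$. If $|x|\ll|t|/\eps$, one integration by parts in $|k|$ gives $\jb{Kt/\eps}^{-1}$.
The kernel is therefore $O(\jb{Kd}^{-1/2})$. By \eqref{Gam1} it is also $O(\jb{d/r_K}^{-A})$. We
take the geometric mean of the two bounds and periodize.
\end{proof}

Since $\beta^2/2\pi=2a$, the bounds \eqref{Gam2} imply
\begin{equation}\label{expG}
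e^{\beta^2\Gamma(z)}\sim1+\min(N,d(z)^{-1})^{2a}.
\end{equation}
The next lemma bounds such factors in the Wiener algebra.

\begin{lemma}\label{Lpair}
Let $V=\sum_{K\le K'}c_K\Gamma_K$ with $|c_K|\le\beta^2$. Let $\varsigma$ be either $\varsigma_D$,
or $\varsigma_{\ge D}$ with $D\ge K'$. Then, uniformly in $t$,
\[
\|\varsigma e^V(t)\|_\A\les(1+\log K')\exp\Big(\sum_{K\le\min(D,K')}c_K\Gamma_K(0)\Big).
\]
\end{lemma}

\begin{proof}
Let $V_K$ be the partial sum up to the scale $K$, so that $|\nabla^jV_K|\les K^j$ for $j\ge1$.
Let $M$ be the exponential on the right-hand side. By \eqref{Gam2}, on the support of $\varsigma$
we have $e^{V_K}\les M$ for all $K\ge\min(D,K')$. Applying \eqref{wiener} at the scale $D$ gives
$\|\varsigma e^{V_D}\|_\A\les M$. For $D<K\le K'$, write
\[
\varsigma(e^{V_K}-e^{V_{K/2}})=\varsigma e^{V_{K/2}}(e^{c_K\Gamma_K}-1).
\]
By Plancherel's identity, $\|\nabla^j\Gamma_K(t)\|_{L^2}\les K^{j-1}$. So \eqref{wiener} at the
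scale $K$ bounds this function by $CM$ in $\A$. It remains to sum over $K$.
\end{proof}

\section{Construction of the stochastic objects}\label{S4}

Let $h=h_\eps=E(t,\nabla)\phi_0+\eps^2\ft G(t,\nabla)\phi_1$ be the linear solution with data
$(\phi_0,\phi_1)$. By \eqref{s2} and the energy inequality,
\[
\|h\|_\circ:=\sup_{t\le T}\big(\|h\|_{H^4}+\|\dt h\|_{H^4}\big)\les1 ,
\]
and $h_\eps\to h_0$ uniformly on $\M$ as $\eps\to0$. Put
$\Theta^\pm=\Theta^\pm_{\eps,N}=\gamma_Ne^{\pm\ii\beta\bP_N\Psi_\eps}$. For an interval
$\mathcal J\subset[0,T]$, define
\[
\mathbf\Theta^\sigma=\ind_{\mathcal J}\Theta^\sigma e^{\ii\beta\sigma h},\qquad
F(\phi)=-\frac{\gamma}{2\ii}\sum_{\sigma=\pm1}\sigma\,\mathbf\Theta^\sigma e^{\ii\beta\sigma\phi}.
\]
All estimates will be uniform in $\mathcal J$. With $\mathcal J=[0,T]$, we have
\begin{equation}\label{veq}
u_{\eps,N}=\bP_N\Psi_\eps+h_\eps+v_{\eps,N},\qquad v_{\eps,N}=G*F(v_{\eps,N}).
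\end{equation}

\subsection{The imaginary multiplicative chaos}

\begin{lemma}\label{Lchaos}
The pair $\mathbf\Theta_{\eps,N}$ converges in $L^2(\Omega;H^{-8})$ as $(\eps,N)\to(0,\infty)$
through admissible values. If $\theta=0$, it also converges as $N\to\infty$, uniformly in
$\eps\in[0,1]$.
\end{lemma}

\begin{proof}
Let $K\le N/2$. The covariances and the cross-covariance of $\bP_N\Psi_\eps$ and $\bP_K\Psi_\eps$
all equal $\sum_{K'<K}\Gamma_{K'}+O((Kd)^{-1/4})$ when $Kd\ge1$. Their exponentials obey the upper
bound in \eqref{expG}. Hence, for bounded $\psi$,
\[
\E\Big|\int_\M(\Theta^+_{\eps,N}-\Theta^+_{\eps,K})\psi\Big|^2
\les\|\psi\|_\infty^2\sum_D\min(D,N)^{2a}D^{-2}\tau_D\,\jb{K/D}^{-1/4}.
\]
By admissibility and \eqref{d0}, $\min(D,N)^{2a}D^{-2}\tau_D\le D^{-2\delta_0}$. So the sum tends to
zero as $K\to\infty$, uniformly in $(\eps,N)$. For fixed $K$, the bounded function
$\Theta^+_{\eps,K}$ converges in $L^2(\Omega\times\M)$ as $\eps\to0$. We conclude by taking for
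$\psi$ the product of $\ind_{\mathcal J}e^{\ii\beta h}$ with a Fourier mode, and summing over the
modes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Psharp}]
The variance is a positive multiple of
\[
\iint_{([0,1]\times\T^2)^2}\ft G(1-t,0)\,\ft G(1-t',0)\sinh\big(\beta^2\Gamma(z-z')\big)dzdz' .
\]
The function $\ft G(\cdot,0)$ is bounded and nonnegative on $[0,1]$, and $\ft G(t,0)\ges1$ on
$[\frac14,1]$. By \eqref{expG}, $\sinh(\beta^2\Gamma)\ge c\min(N,d^{-1})^{2a}-C$. For
$K\ge\eps^{-1}$, the region $d\sim K^{-1}$ has volume comparable to $\eps K^{-3}$. Summing over $K$
gives the claim.
\end{proof}

\subsection{Moments of the perturbation series}
Let $g_i\in\mathcal G_{J_i}$ for $1\le i\le n$, with $g_2,\dots,g_n$ even in $x$. For a complex
function $\psi$ on $\M$ and a point $z_*$, put
\[
\mathcal T_{\mathbf g}[\psi](z_*)=\sum_{\sigma\in\{\pm1\}^n}\int_{(\mathcal J\times\T^2)^n}
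g_1(z_*-z_1)\prod_{i=2}^n\Big(\sum_{j=1}^n\sigma_jg_i(z_j-z_i)\Big)
\prod_{i=1}^n\sigma_i\Theta^{\sigma_i}(z_i)e^{\ii\beta\sigma_i\psi(z_i)}dz .
\]
Expanding the inner sums assigns a parent $j$ to each $i\ge2$. Cycles vanish by causality, so this
is a sum over the trees on $\{1,\dots,n\}$ rooted at $1$.

\begin{proposition}\label{Pmom}
Let $(\eps,N)$ be admissible, let $K_0$ be dyadic, and let $M\ge1$. Let $\psi$ be deterministic,
and suppose that for all $t\in[0,T]$ and $q\in[-1,1]$,
\begin{equation}\label{psi}
\|e^{\ii\beta q\psi(t)}\|_\A+\sum_k\jb{k/K_0}^2
\big(|\ft\psi(t,k)|+\tau_{K_0}|\dt\ft\psi(t,k)|\big)\le M .
\end{equation}
Then, for every $p<\infty$,
\[
\|\mathcal T_{\mathbf g}[\psi](z_*)\|_{L^p(\Omega)}\les_{n,p}
M^{3n}K_0^{2\#\{i:J_i\le K_0\}}\prod_iJ_i^{-\delta_0/2}.
\]
\end{proposition}

\begin{proof}
We may take $p$ even. Let $I$ be the disjoint union of $p$ copies of $\{1,\dots,n\}$, called
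\emph{replicas}. We add a vertex $*$ with the fixed position $z_*$. Up to a sign, the $p$-th moment
equals
\begin{equation}\label{gas}
\sum_\sigma\int\prod_{i\in I}\sigma_ie^{\ii\beta\sigma_i\psi(z_i)}\mathcal L_i
\prod_{i<j}\prod_{K}e^{-\beta^2\sigma_i\sigma_j\Gamma_K(z_i-z_j)}dz ,
\end{equation}
where $\psi$ stands for $\overline\psi$ in half of the replicas. Here $\mathcal L_i=g_i(z_*-z_i)$ if
$i$ is the root of its replica. Otherwise $\mathcal L_i=\sum_j\sigma_jg_i(z_j-z_i)$, where $j$ runs
over the replica of $i$. Constants in this proof may depend on $|I|$.

\smallskip\noindent\textbf{Step 1: Expansion.}
We go through the scales in decreasing order and split \eqref{gas} into terms. Each term carries
effective charges $q_j$ and couplings $s_{ij}$. Initially $q_j=\sigma_j$ and $s_{ij}=1$. They change
only in Step~2. The factor containing $\psi(z_j)$ is $e^{\ii\beta q_j\psi(z_j)}$, and the Coulomb
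factors at the scales not yet reached are $e^{-\beta^2s_{ij}\sigma_i\sigma_j\Gamma_K}$.

Each term also contains \emph{pending factors}. These have the form $\jb{\nu,\psi}$, or
\[
\jb{\nu,g\nu'}=\iint g(z-z')\,\nu(dz)\nu'(dz')\qquad\text{with }g=g_i\text{ or }g=\Gamma_{K'} .
\]
Their \emph{labels} are $K_0$, $J_i$ and $K'$, respectively. Each \emph{end} $\nu,\nu'$ is of one of
three kinds. It is the point mass at a vertex, or a \emph{free end} $\sum_jq_j\delta_{z_j}$ with the
current charges, or a \emph{leg}, as defined in Step~2. Initially the pending factors are the
$\mathcal L_i$.

Some factors will be declared \emph{links}, which join the vertices at their two ends. The
\emph{components} at scale $K$ are the connected components of $I\cup\{*\}$ under the links of label
at least $K$. At the scale $K$ we do the following.
\begin{itemize}
\item[(a)] In each pending factor $\jb{\nu,g\nu'}$ of label $K$, we expand the free end, if there is
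one, into single vertices. The factor becomes a link.
\item[(b)] For $i,j\in I$ in different components at scale $2K$, we write the Coulomb factor of scale
$K$ as $1+(e^{-\beta^2s_{ij}\sigma_i\sigma_j\Gamma_K}-1)$. The second summand is a link of label $K$.
\item[(c)] For each pair $i,j\in I\cup\{*\}$ that lies in one component for the first time, we insert
$1=\varsigma_{\ge K}+\sum_{D<K}\varsigma_D$, evaluated at $z_i-z_j$. Let $D_{ij}\le K$ be the index
chosen.
\item[(d)] If $K_0<K\le N$, we renormalize the critical components as in Step~2.
\end{itemize}
The \emph{clusters} at scale $K$ are the connected components of the graph $\{D_{ij}\ge K\}$. They
refine the components and have $d$-diameter $O(K^{-1})$ if $K\ge2$. A cluster $Q$ is \emph{neutral} if
$\sum_{j\in Q\cap I}\sigma_j=0$, and \emph{charged} otherwise. In (c) we also split the sum over
$\sigma$ according to which clusters are neutral.

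A vertex $i\in I$ is \emph{open} at scale $K$ if $J_i<K$. If $i$ is not open, then by causality its
link vanishes unless it joins $i$ to $*$ or to a later vertex of the same replica. We discard the
terms that vanish identically. A component $S\not\ni*$ then has an open vertex in each replica that
it meets. If it has only one open vertex $r$, then it lies in one replica and $t_r$ is its latest
time. We call $S$ \emph{critical} if $*\notin S$, it has exactly one open vertex, and all its clusters
are neutral.

\smallskip\noindent\textbf{Step 2: Renormalization.}
Let $S$ be critical at scale $K$, with open vertex $r$. Whenever a pending factor has a leg in $S$
and a free end, we split the free end into its parts inside and outside $S$. A factor with kernel
$\Gamma_{K'}$ and both ends in $S$ ceases to be pending and is never modified again. The part of
$\mathcal L_r$ with both ends in $S$ vanishes by causality, and we drop it. The legs in $S$ of the
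remaining pending factors are called \emph{external}. A leg has weight one, or weight two if it has
been symmetrized as described below. If the external legs of $S$ have total weight at least two, we
do nothing more.

Otherwise, the integrand is the product of three parts. The first is an inner factor, which depends
only on $(z_j,\sigma_j)_{j\in S}$ and includes the Coulomb factors of the pairs in $S$. The second is
the factor containing the external leg, if there is one. The third, denoted by $\mathcal O(\rho)$,
depends on $S$ only through $z_r$ and $\rho=\sum_{j\in S}q_j\delta_{z_j}$. Indeed, no cutoffs have been
inserted between different components, and $s_{jl}\sigma_j\sigma_l=q_jq_l$ for $j\in S$ and
$l\notin S$. So $\rho$ occurs only in free ends and in
\begin{equation}\label{outer}
\exp\Big(\ii\beta\jb{\rho,\psi}-\beta^2\sum_{K'<K}\jb{\rho,\Gamma_{K'}\rho'}\Big),\qquad
\rho'=\sum_{l\in I\setminus S}q_l\delta_{z_l}.
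\end{equation}
We write
\[
\mathcal O(\rho)=\mathcal O(0)+\int_0^1\frac{d}{ds}\mathcal O(s\rho)\,ds .
\]
In both summands we multiply $q_j$ and $s_{jl}$, for $j\in S$ and $l\notin S$, by $s$. In the first
summand $s=0$.

In the second summand, the derivative either replaces a free end by $\rho$, or brings down from
\eqref{outer} a new pending factor $\jb{\rho,\psi}$ or $\jb{\rho,\Gamma_{K'}\rho'}$ with $K'<K$. In the
latter factor $\rho'$ is a free end. In each case we call this copy of $\rho$ a \emph{leg created at
scale $K$}, and its coefficients are frozen from now on. It is external and has weight one.

Now consider the first summand. Suppose that there is no external leg, and flip $\sigma_j$ for all
$j\in S$. The $|S|$ factors $\sigma_j$ change sign, as do the $|S|-1$ factors $\mathcal L_j$ with
$j\in S\setminus\{r\}$. All other factors are unchanged. Hence the sum over $\sigma$ vanishes. Suppose
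instead that there is one external leg $\nu$. The reflection $x_j\mapsto2x_r-x_j$, $j\in S$, preserves
the inner factor and $\mathcal O(0)$. So we may replace $\nu$ by the average of $\nu$ and its
reflection. We then say that $\nu$ is \emph{symmetrized at scale $K$}.

After at most two such operations, the external legs of $S$ have total weight at least two in every
remaining term. This persists as long as $S$ is a component, because an external leg joins $S$ to the
outside when its factor becomes a link. The components at all scales form a nested family. Hence at
most $2|I|$ operations are performed in total.

We record two properties of this construction. First, every renormalized set is a union of neutral
clusters, and the clusters are nested. By induction, $\sum_{j\in Q}q_j=0$ for every cluster $Q$ of a
critical component. A leg created at scale $K_1$ is therefore a bounded combination of differences
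\begin{equation}\label{diff}
\delta_{z_j}-\delta_{z_{j'}}\qquad\text{with }d(z_j-z_{j'})\les K_1^{-1}.
\end{equation}
Second, at each scale, $s_{ij}$ is the probability that $i$ and $j$ lie in the same block of a random
partition of $I$. This partition is obtained by separating $S$ from its complement with probability
$1-s$, independently for each operation. So, with $s_{ii}=1$, the sum
$\sum_{i,j\in Q\cap I}s_{ij}\sigma_i\sigma_j$ is the expectation of a sum of squares of integers that add
up to the charge of $Q$. This gives
\begin{equation}\label{charge}
\sum_{i,j\in Q\cap I}s_{ij}\sigma_i\sigma_j\ge\ind_{\{Q\text{ is charged}\}}.
\end{equation}

\smallskip\noindent\textbf{Step 3: Localization.}
At the end of the procedure there is a single component. Consider a final term, and let
$K_*\ge\max_iJ_i$ be the largest label of its links. The term is specified by a bounded number of
choices and of dyadic scales not exceeding $K_*$. So there are $O((1+\log K_*)^C)$ terms for each $K_*$.
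Put $\Lambda=K_*^\kappa$, where $\kappa>0$ is small depending on $|I|$.

Each link is a bounded combination of kernels evaluated at differences of points of its ends. These
points are vertices, or reflections of vertices about another vertex of their component. Suppose that
every link of label $K'\ge K$ has at least one such difference of length $d\le\Lambda r_{K'}$. By
induction on the mergers, the components at scale $K$ then have diameter $O(\Lambda r_K)$. If this
supposition fails, some link is $O(K_*^{-A})$ for every $A$, by \eqref{range}. The product of the other
factors is $O(K_*^CM^{3|I|})$. We may therefore restrict to the terms in which
\begin{equation}\label{diam}
D_{ij}\ges(\Lambda r_K)^{-1}\quad\text{whenever $i,j$ lie in one component at scale $K$}.
\end{equation}
In particular, a component at a parabolic scale $K$ lies in one cluster at the scale $cK/\Lambda$. The
components change at most $|I|$ times. Hence components and clusters coincide at all but
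$O(1+\log\Lambda)$ parabolic scales.

\smallskip\noindent\textbf{Step 4: Integration.}
We fix the charges, the parameters $s$ and the times, and apply Lemma~\ref{Ltree} to $V=I\cup\{*\}$. The
$B_l$ are links that merge two components, taken in their order of creation. The product of all other
factors is $B$. We regard the factors containing $\psi$ as functions of $x_j-x_*$. In each end we may insert
enlarged copies of the cutoffs, which equal one on the support of the integrand and are bounded in $\A$.

We first estimate the legs. Consider a leg created at scale $K_1$ in a factor of label $K'<K_1$. By
\eqref{Gclass} and \eqref{Gam1}, each Fourier mode of the kernel tests the leg against a multiple of
$b(t)e^{\ii k\cdot x}$, where $|k|\le2K'$ and $|b|+\tau_{K'}|b'|\le1$. With the cutoffs, \eqref{diff} shows
that the result has $\A$-norm
\[
O\big(K'/K_1+\tau_{K_1}/\tau_{K'}\big)=O(K'/K_1).
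\]
Suppose that the leg was symmetrized about $x_r$ at a scale $K_2\in(K',K_1]$. Then
$e^{\ii k\cdot x}$ is replaced by $e^{\ii k\cdot x_r}\cos(k\cdot(x-x_r))$. We use
\[
\cos(y+y')-\cos y=(\cos y'-1)\cos y-\sin y\sin y'
\]
with $y=k\cdot(x_{j'}-x_r)$ and $y'=k\cdot(x_j-x_{j'})$. By \eqref{diam} and \eqref{tau}, the $\A$-norm is now
at most a constant times
\[
\Big(\frac{K'}{K_1}\Big)^2+\frac{K'}{K_1}\min(1,\Lambda K'r_{K_2})+\frac{\tau_{K_1}}{\tau_{K'}}
\les\Lambda\,\frac{K_2}{K_1}\,\frac{\tau_{K_2}}{\tau_{K'}} .
\]
If a factor has two legs, the two gains multiply. Indeed, its kernel is then $\Gamma_{K'}$ with $K'<N$, and
\eqref{Gam1} holds with $j=2$. For $\jb{\nu,\psi}$, the same bounds hold with $K'=K_0$ and a factor $M$, by
\eqref{psi}.

Thus a leg gains $2^{-1}$ at each scale in $(K',K_1]$. If it is symmetrized, this improves to $2^{-\omega_K}$
at each scale $K\in(K',K_2]$. By Step~2, every critical component at a scale $K\in(K_0,N]$ gains
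$2^{-\omega_K}$ from its own external legs. At a scale $K\le K_0$, every critical component contains a vertex
with $J_i<K_0$. So we may count the same gain at these scales as well, at the total cost
$K_0^{2\#\{i\in I:J_i\le K_0\}}$.

Apart from the legs, each $\mathcal L_i$ contributes $\tau_{J_i}^{-1}$, and each merging link of label $K$
contributes a further $K^{-2}$. For the links in (b), this holds because $\|\Gamma_K\|_\A\les1$ and
$|\ft\Gamma_K|\les K^{-2}$. The factors containing $\psi$ contribute $M^{3|I|}$.

We bound the remaining Coulomb factors by Lemma~\ref{Lpair}. The couplings and the clusters change a bounded
number of times. Also $D_{ij}\ges K$ whenever $i,j$ lie in one cluster at scale $K$, since otherwise the term
vanishes. By \eqref{Gam2}, we may therefore replace $\beta^2\Gamma_K(0)$ by $2a_K\log2$, where
$a_K=a\ind_{K\le N}$, and sum over the pairs within clusters. By \eqref{charge}, up to a power of $1+\log K_*$
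in total, each cluster $Q$ contributes at most $2^{a_K(|Q\cap I|-\ind_{\{Q\text{ charged}\}})}$ at the scale $K$.

Finally, we integrate over the times along a spanning tree that maximizes the $D_{ij}$. Each cluster $Q$ at
scale $K$ contributes $2^{-\omega_K(|Q|-1)}$.

Altogether, the term is bounded by
\begin{equation}\label{bound}
C\Lambda^CM^{3|I|}K_0^{2\#\{i\in I:J_i\le K_0\}}\prod_{K\ge2}\prod_S2^{E_S},
\end{equation}
where $S$ runs over the components at scale $K$, and $E_S$ is as follows. Let $n_S=|S\cap I|$. Let $S$ have $o$
open vertices and $b$ clusters, of which $b_1$ are charged. Put $\iota=1$ if $S$ is critical and $K\le N$, and
$\iota=0$ otherwise. Then
\[
E_S=\begin{cases}
\omega_K(b-o-\iota)-2(n_S-1)+a_K(n_S-b_1),&*\notin S,\\
\omega_K(b-1-o)-2n_S+a_K(n_S-b_1),&*\in S .
\end{cases}
\]

\smallskip\noindent\textbf{Step 5: Power counting.}
By Step~3, we may assume that $b=1$ at all parabolic scales, at the cost of another factor $C\Lambda^C$. Recall
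that $o\ge1$ if $*\notin S$. If $K>N$, then $a_K=0$ and $E_S\le-(|S|-1)$. Let now $K\le N$.

Suppose that $K$ is parabolic. Put $\bar n_S=n_S-1$ if $*\notin S$ and $S$ is charged, and $\bar n_S=n_S$
otherwise. If $*\notin S$, then
\[
E_S=-(2-a)n_S+2(2-o-\iota)-ab_1 ,
\]
and $o+\iota\ge2$ when $b_1=0$. Hence $E_S\le-(2-a)\bar n_S$. The same bound is immediate if $*\in S$. Thus
\begin{equation}\label{Epar}
E_S\le-\delta_0(|S|-1)-(2-a-\delta_0)\bar n_S .
\end{equation}

Suppose that $K$ is hyperbolic. For a cluster $Q\not\ni*$, put
$e(Q)=1-(2-a)|Q|-a\ind_{\{Q\text{ charged}\}}$. If $Q$ is neutral, then $|Q|\ge2$ and
$e(Q)\le(a-\frac32)|Q|$. If $Q$ is charged, then $e(Q)=-1-(2-a)(|Q|-1)$. With $Q_*$ denoting the cluster of $*$,
we have
\[
E_S=2-o-\iota+\sum_Qe(Q)\quad(*\notin S),\qquad
E_S\le\sum_{Q\ne Q_*}e(Q)-(2-a)|Q_*\cap I|\quad(*\in S).
\]
The quantity $2-o-\iota$ is at most $1$, and at most $0$ if all clusters are neutral. Let $n_S^0$ be the number of
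vertices in the neutral clusters of $S$ other than $Q_*$. In all cases we obtain
\begin{equation}\label{Ehyp}
E_S\le-\delta_0(|S|-1)+(a-\tfrac32+\delta_0)\,n_S^0 .
\end{equation}

We claim that the last terms in \eqref{Epar} and \eqref{Ehyp} have a total that is bounded above. This is clear
if $a-\frac32+\delta_0\le0$ or $\eps N\le1$. Otherwise, let $n^0$ be the maximum of $\sum_Sn_S^0$ over the
hyperbolic scales $K\le N$. A charged component is not a union of neutral clusters. So $\sum_S\bar n_S\ge n^0$ at
every parabolic scale. Up to $O(1)$, the total is then at most
\[
n^0\Big[(a-\tfrac32+\delta_0)\log_2(\eps N)-(2-a-\delta_0)\log_2\eps^{-1}\Big]
\le\frac{n^0}2\log_2(\eps N^\theta)\le0 ,
\]
by \eqref{d0} and admissibility.

At each scale, $\sum_S(|S|-1)$ is at least $\#\{i\in I:J_i\ge K\}$, and it is at least $1$ if $K\le K_*$. The
double product in \eqref{bound} is thus $O(\Lambda^CK_*^{-\delta_0/2}\prod_{i\in I}J_i^{-\delta_0/2})$. For small
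$\kappa$ we can sum over all terms. Taking the $p$-th root completes the proof.
\end{proof}

\subsection{Uniformity in the background}
For $\bJ=(J_1,\dots,J_n)$, define
\[
W_\bJ[\phi]=\Big(\frac{-\gamma}{2\ii}\Big)^n(\ii\beta)^{n-1}\,
\mathcal T_{(G_{J_1},\dots,G_{J_n})}[h+\phi].
\]
This is a polynomial in $\mathbf\Theta\in H^{-8}$. Let $DW_\bJ$ be its derivative in $\phi$. Given $R\ge1$, put
\[
Y_{\bJ,K}=\sup_{\phi\in B_K(R+1)}\Big(\|W_\bJ[\phi]\|_{J_1}
+\sup_{\|\eta\|_{H^8(\M)}\le1}\|DW_\bJ[\phi]\eta\|_{J_1}\Big),\qquad\delta=\frac{\delta_0}{12}.
\]

\begin{proposition}\label{Punif}
There is an absolute constant $C_0$ with the following property. For every $m$ there is a choice of $\ell$ such
that, for admissible $(\eps,N)$, $n\le m$, $J_2,\dots,J_n>K$ and $p<\infty$,
\[
\|Y_{\bJ,K}\|_{L^p(\Omega)}\les_{m,p,R}K^{C_0n}\prod_iJ_i^{-3\delta}.
\]
If in addition $\eps K\le1$ and $J_1>K$, the factor $K^{C_0n}$ can be omitted.
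\end{proposition}

It is essential that $C_0$ and $\delta$ do not depend on $m$.

\begin{proof}
We allow $h$ to be any complex function in a fixed ball for $\|\cdot\|_\circ$. Suppose that a random linear map
$\mathcal A$ satisfies $\|\mathcal A\eta\|_{L^p(\Omega)}\le b\|\eta\|_{C^5(\M)}$ for all deterministic $\eta$. Extending
$\eta$ periodically and expanding it in a Fourier series, we see that the operator norm of $\mathcal A$ on $H^8(\M)$ is
$O(b)$ in $L^p(\Omega)$. By Cauchy's formula for $h+\zeta\eta$, it therefore suffices to bound
$\sup_\phi\|W_\bJ[\phi]\|_{J_1}$. The same argument, applied to Proposition~\ref{Pmom} with $n=1$, with $h$ and
$h+\frac\pi{2\beta}$, and with a kernel $g_1\in\mathcal G_1$ such that $g_1(z_*-\cdot)=1$ on $\M$, shows that
$\|\mathbf\Theta\|_{H^{-8}}$ has bounded moments of all orders.

The class $\mathcal G_{J_1}$ is stable under scaled derivatives. Sobolev's embedding in $z_*$ costs $J_1^{4/p}$, and we
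can take $p$ large. So it suffices to bound $\sup_\phi|\mathcal T_{\mathbf g}[h+\phi](z_*)|$ at a fixed point $z_*$.

Put $J_*=\max(K,J_1,\dots,J_n)$ and $\Lambda=J_*^\kappa$, where $\kappa$ is small depending on $m$. Put $\rho=\Lambda$
for the first assertion and $\rho=\Lambda/K$ for the second. In both cases $\rho\ge\Lambda r_{J_i}$ for all $i$. Let
$\varsigma(z)=\chi(|x-x_*|/\rho)\chi((t-t_*)/\rho^2)$, where the first factor is omitted if $\rho\ge1$. If
$\varsigma(z_i)\ne1$ for some $i$, then every tree has an edge of length $d\ge\rho/n$. By \eqref{range}, replacing $\phi$
by $\varsigma\phi$ changes $\mathcal T_{\mathbf g}$ by $O(J_*^{-A}\|\mathbf\Theta\|_{H^{-8}}^n)$ for every $A$.

The function $\varsigma\phi$ is bounded in $\|\cdot\|_K$ and supported in a box of size $\rho^2\times\rho\times\rho$. Hence
$h+\varsigma\phi$ satisfies \eqref{psi} with $K_0=K$ and $M\les\rho K$, by \eqref{wiener} and its analogue with two more
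derivatives. Next, we have $\mathcal T_{\mathbf g}[h+\varsigma\phi](z_*)=\Xi(e_\phi)$, where
\[
e_\phi=\Big(\bigotimes_ie^{\ii\beta\sigma_i\varsigma\phi}\Big)_\sigma\in\big(H^8(\M)^{\otimes n}\big)^{2^n}
\]
and $\Xi$ is a random linear functional with $\|\Xi\|\les J_*^{Cn}\|\mathbf\Theta\|_{H^{-8}}^n$. We expand
$e^{\pm\ii\beta\varsigma\phi}-1$ in a Fourier series on a slightly larger box. We keep the spatial frequencies up to
$\Lambda K$ and the temporal frequencies up to $\Lambda/\tau_K$. This approximates all the $e_\phi$, with an error
$O(J_*^{Cn}\Lambda^{-\ell})$, by a space of dimension $O((\rho K)^{4n}\Lambda^{3n})$. For large $\ell$, the error term in
Lemma~\ref{Lsup} is negligible. That lemma and Proposition~\ref{Pmom} give
\[
\Big\|\sup_\phi|\Xi(e_\phi)|\Big\|_{L^p(\Omega)}\les
(\rho K)^{7n}\Lambda^{3n}K^{2\cdot\ind_{\{J_1\le K\}}}\prod_iJ_i^{-\delta_0/2}.
\]
Both assertions follow if $\kappa$ is small enough.
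\end{proof}

\section{Well-posedness and convergence of the dynamics}\label{S5}

\subsection{Summation of the series}
This subsection is deterministic, and $\mathbf\Theta$ is any pair of elements of $H^{-8}$. For a finitely supported
sequence $\lambda=(\lambda_J)$ of complex numbers, consider
\begin{equation}\label{feq}
f=F\Big(\phi+\sum_J\lambda_JG_J*f\Big).
\end{equation}
Since $G_J$ vanishes for $t<\tau_J$, finitely many Picard iterations give the unique solution $f(\lambda,\phi)$. It is an
entire function of $(\lambda,\phi)$. The usual expansion in labelled rooted trees reads
\begin{equation}\label{series}
G_{J_1}*f(\lambda,\phi)=\sum_{n\ge1}\frac1{(n-1)!}\sum_{J_2,\dots,J_n}
\lambda_{J_2}\cdots\lambda_{J_n}W_\bJ[\phi].
\end{equation}
Fix a dyadic $L$, and let $\lambda$ be supported in $\{J>L\}$. We define coefficients $w_\bn[\phi]$ and $\Phi_\bn[\phi]$,
indexed by multi-indices $\bn=(n_J)_{J>L}$, by
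\[
\sum_{J>L}\lambda_JG_J*f(\lambda,\phi)=\sum_\bn\lambda^\bn w_\bn[\phi],\qquad
G_{\le L}*f(\lambda,\phi)=\sum_\bn\lambda^\bn\Phi_\bn[\phi].
\]
Put $C_1=C_0+2$.

\begin{proposition}\label{Psum}
There are $m$ and $C_2$, depending only on $\delta$, with the following property. Let $L$ be large depending on $R$, $T$
and $\ell$, and let $\bar L\in\{1,L\}$. Assume that for all $n\le m$,
\begin{align}
Y_{\bJ,K}&\le K^{C_1n}\prod_iJ_i^{-\delta}&&\text{if }K\ge L\text{ and }J_2,\dots,J_n>K,\label{H1}\\
Y_{\bJ,\bar L}&\le\prod_iJ_i^{-\delta}&&\text{if }J_1,\dots,J_n>L.\label{H2}
\end{align}
Then, for all $\phi\in B_{\bar L}(R)$ and all $\bn$,
\begin{equation}\label{coef}
\|w_\bn[\phi]\|_{L^\infty}\le\prod_JJ^{-\delta n_J/4},\qquad
\|\Phi_\bn[\phi]\|_L\le L^{C_2}\prod_JJ^{-\delta n_J/4}.
\end{equation}
\end{proposition}

\begin{proof}
Put $\alpha=\delta/16$. Choose integers $B\ge4C_1/\delta$ and $P\ge(4C_1+2\delta)/\delta$. Put $Q=B^P$, and choose
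$m\ge20Q(C_1+20)/\alpha$.

\smallskip\noindent\textbf{Step 1: A model with gaps.}
Fix $j\in\{0,\dots,P-1\}$. Put $L_0=L$ and $L_k=L^{2B^jQ^{k-1}}$ for $k\ge1$. Then $L_k^2\le L_{k+1}\le L_k^Q$ for all
$k\ge0$. Define radii
\[
\varrho_J=\begin{cases}J^{-C_1}&\text{if }L_k<J\le L_k^B\text{ for some }k\ge1,\\
J^{\delta/2}&\text{otherwise},\end{cases}
\]
and fix $\lambda$ with $|\lambda_J|\le\varrho_J$. By the choice of $B$,
\begin{equation}\label{gap}
|\lambda_J|\,L_k^{C_1}J^{-\delta}\le J^{-\delta/4}\qquad\text{for }k\ge1\text{ and }J>L_k .
\end{equation}
For $\zeta\in\mathbb C$, put
\[
f_k(\zeta,\phi)=f(\zeta\lambda\ind_{J>L_k},\phi),\qquad
w^k(\zeta,\phi)=\zeta\sum_{L_k<J\le L_{k+1}}\lambda_JG_J*f_k(\zeta,\phi).
\]
Uniqueness for \eqref{feq} gives
\begin{equation}\label{flow}
f_k(\zeta,\phi)=f_{k+1}\big(\zeta,\phi+w^k(\zeta,\phi)\big).
\end{equation}
Let $\mathcal B_0=B_{\bar L}(R)$, and $\mathcal B_k=B_{L_k}(R+2\sum_{i<k}L_i^{-\alpha})$ for $k\ge1$. These radii are at most
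$R+1$. We prove, by downward induction on $k$, that for $\phi\in\mathcal B_k$,
\begin{align}
\|G_J*f_k(\zeta,\phi)\|_J&\le2L_k^{C_1}&&\text{if }k\ge1,\ J\le L_k,\ |\zeta|\le L_k^\alpha,\label{ak}\\
\|w^k(\zeta,\phi)\|_{L_{k+1}}&\le L_k^{-\alpha}&&\text{if }k\ge0,\ |\zeta|\le L_k^{3\alpha/2}.\label{bk}
\end{align}
For large $k$ we have $f_k=F(\phi)$ and $w^k=0$, so both bounds follow from \eqref{H1}.

\smallskip\noindent\textbf{Step 2: The inductive step.}
Assume \eqref{ak} at level $k+1$, and fix $\phi\in\mathcal B_k$. Write $K=L_k$, $K'=L_{k+1}$ and $M=(K')^{C_1+20}$, so that
$K^{-\alpha m/2}\le M^{-10}$. We work in the norm $\|\cdot\|=\|\cdot\|_{K'}$. Put
\[
H(\zeta,w)=\zeta\sum_{K<J\le K'}\lambda_JG_J*f_{k+1}(\zeta,\phi+w).
\]
By the induction hypothesis, $\|H\|\le(K')^{C_1+2}$ for $|\zeta|\le K^{2\alpha}$ and $\|w\|\le2K^{-\alpha}$. By Cauchy's
estimates, $H$ and its first two derivatives in $w$ are bounded by $M$ for $\|w\|\le K^{-\alpha}$. By \eqref{flow},
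\begin{equation}\label{fix}
w^k(\zeta,\phi+\eta)=H\big(\zeta,\eta+w^k(\zeta,\phi+\eta)\big).
\end{equation}

Let $\bar w(\zeta)$ and $\bar U(\zeta)$ be the Taylor polynomials of degree $m$ at $\zeta=0$ of $w^k(\zeta,\phi)$ and
$1+Dw^k(\zeta,\phi)$. We apply \eqref{series}, together with \eqref{H1} and \eqref{gap} if $k\ge1$, or with \eqref{H2} if
$k=0$. The coefficient of $\zeta^n$ in $\bar w$ has norm at most $(\sum_{J>K}J^{-\delta/4})^n\le(CK^{-4\alpha})^n$. The same
bound holds for $\bar U$ with an extra factor $C(K')^{16}$, since $\|\eta\|_{H^8}\les(K')^{16}\|\eta\|$. Hence, for
$|\zeta|\le K^{2\alpha}$,
\[
\|\bar w\|\le\tfrac12K^{-\alpha},\qquad\|\bar U\|\le M .
\]
Define
\[
e=H(\zeta,\bar w)-\bar w,\qquad e'=\bar U\big(1-DH(\zeta,\bar w)\big)-1 .
\]
On this disc, $\|e\|\le2M$ and $\|e'\|\le3M^2$. Differentiating \eqref{fix} in $\eta$ shows that $1+Dw^k$ is the inverse of
$1-DH(\zeta,w^k)$ for small $\zeta$. So $e$ and $e'$ both vanish to order $m+1$ at $\zeta=0$. By the Schwarz lemma,
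\[
\|e\|\le2M^{-9},\qquad\|e'\|\le3M^{-8}\qquad\text{for }|\zeta|\le K^{3\alpha/2}.
\]
The difference $y=w^k(\zeta,\phi)-\bar w$ satisfies $(1-DH(\zeta,\bar w))y=e+q(y)$. Here $\|q(y)\|\le M\|y\|^2$ as long as
$\|y\|\le M^{-3}$. Applying $\bar U$, we find that under this condition
\[
\|y\|\le2M^{-8}+M^2\|y\|^2+3M^{-8}\|y\|,\qquad\text{and hence}\qquad\|y\|\le4M^{-8}.
\]
The function $y$ is continuous in $\zeta$ and vanishes at $0$. So the last bound holds on the whole disc
$|\zeta|\le K^{3\alpha/2}$. This proves \eqref{bk}.

Let now $k\ge1$ and $J\le K$. By \eqref{flow}, \eqref{bk} and the induction hypothesis, $\|G_J*f_k\|_J\le2(K')^{C_1}$ for
$|\zeta|\le K^{3\alpha/2}$. On the disc $|\zeta|\le K^\alpha$, the Taylor remainder of order $m$ is therefore
$O((K')^{C_1}K^{-\alpha m/2})$. By \eqref{H1} and \eqref{gap}, the Taylor polynomial of degree $m-1$ is bounded there by
$K^{C_1}\sum_{n\ge0}(CK^{-3\alpha})^n$. This proves \eqref{ak}.

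\smallskip\noindent\textbf{Step 3: Filling the gaps.}
Take $\zeta=1$ and iterate \eqref{flow}, \eqref{ak} and \eqref{bk}. For $\phi\in\mathcal B_0$ and $|\lambda_J|\le\varrho_J$ we get
\[
\Big\|\sum_{J>L}\lambda_JG_J*f\Big\|_{L^\infty}\le\sum_kL_k^{-\alpha}\le1,\qquad
\|G_{\le L}*f\|_L\le\sum_{J\le L}2L_1^{C_1}\le L^{C_2}.
\]
Cauchy's inequalities give \eqref{coef} with $\prod_J\varrho_J^{-n_J}$ in place of $\prod_JJ^{-\delta n_J/4}$. This holds for each of
the $P$ values of $j$. A given $J$ satisfies $\varrho_J=J^{-C_1}$ for at most one of them. So the geometric mean of its $P$ radii is
at least
\[
J^{\frac\delta2(1-\frac1P)-\frac{C_1}P}\ge J^{\delta/4}.
\]
Taking the geometric mean of the $P$ bounds proves \eqref{coef}.
\end{proof}

From now on, $m$ is as in Proposition~\ref{Psum} and $\ell$ is as in Proposition~\ref{Punif}. Under \eqref{H1} and \eqref{H2}, the
series
\[
\mathcal W[\phi]=\sum_\bn w_\bn[\phi],\qquad\Phi[\phi]=\sum_\bn\Phi_\bn[\phi]
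\]
converge absolutely and uniformly on $B_{\bar L}(R)$. Since $w_{\mathbf 0}=0$, we have
$\|\mathcal W\|_{L^\infty}\le\prod_{J>L}(1-J^{-\delta/4})^{-1}-1\le1$.

Suppose that $\mathbf\Theta=\mathbf\Theta_{\eps,N}$ with $N<\infty$, and that $\phi$ is real. The partial sums over the $\bn$ supported
in $\{J\le J'\}$ correspond to $\lambda=\ind_{L<J\le J'}$ in \eqref{feq}. Letting $J'\to\infty$, we obtain
\begin{equation}\label{ident}
\mathcal W[\phi]=(G-G_{\le L})*F(\phi+\mathcal W[\phi]),\qquad\Phi[\phi]=G_{\le L}*F(\phi+\mathcal W[\phi]).
\end{equation}
The first equation has at most one bounded real solution, by Gronwall's inequality in $L^2(\T^2)$. The same is true of \eqref{veq}.

\subsection{Local theory}
Assume that $\eps\bar L\le1$, and define
\[
Z=\sum_{n\le m}\Big(\sum_K\sum_{J_1}\sum_{J_2,\dots,J_n>K}K^{-(C_0+1)n}Y_{\bJ,K}\prod_iJ_i^{2\delta}
+\sum_{J_1,\dots,J_n>\bar L}Y_{\bJ,\bar L}\prod_iJ_i^{2\delta}\Big).
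\]
By Proposition~\ref{Punif}, the moments of $Z$ are bounded uniformly in $\bar L$ and in the admissible pair $(\eps,N)$. The inequality
$Z\le L^\delta$ implies \eqref{H1} and \eqref{H2}. Moreover,
\begin{equation}\label{prob}
\PP(Z\ge L^\delta)\les_{p,R}L^{-p}\qquad\text{for every }p.
\end{equation}

When $\theta=0$ we also allow $N=\infty$, using the limit from Lemma~\ref{Lchaos}. Each $Y_{\bJ,K}$ is a continuous function of
$\mathbf\Theta$, and the series defining $Z$ converges in $L^1(\Omega)$ uniformly in $N$. Hence
\begin{equation}\label{Zconv}
Z_{\eps,N}\to Z_{\eps,\infty}\quad\text{in probability as }N\to\infty,
\end{equation}
and \eqref{prob} holds for $N=\infty$ as well.

For parameters $\mathsf p=(\eps,N)$ and $\mathsf p'=(\eps',N')$, put
\[
\Delta(\mathsf p,\mathsf p')=\sup_{\phi\in B_{\bar L}(R)}\big(\|\Phi_{\mathsf p}[\phi]-\Phi_{\mathsf p'}[\phi]\|_L
+\|\mathcal W_{\mathsf p}[\phi]-\mathcal W_{\mathsf p'}[\phi]\|_{L^\infty}\big)
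\]
on the event $\{Z_{\mathsf p},Z_{\mathsf p'}\le L^\delta\}$, and $\Delta=0$ otherwise. The coefficients $w_\bn$ and $\Phi_\bn$ are polynomials in
$\mathbf\Theta\in H^{-8}$. Their kernels $G_J$ converge in $C^\infty$ as $\eps\to0$, and the norm $\|\cdot\|_L$ does not depend on $\eps\le L^{-1}$. By
Lemma~\ref{Lchaos} and \eqref{coef}, for fixed $L$,
\begin{equation}\label{Dconv}
\Delta(\mathsf p,\mathsf p')\to0\quad\text{in probability}
\end{equation}
as $\mathsf p,\mathsf p'\to(0,\infty)$. When $\theta=0$, this also holds as $N,N'\to\infty$ with $\eps=\eps'$ fixed.

Take first $\bar L=R=1$ and $\mathcal J=[t_0,t_1]$. The kernel $G_{\le L}$ vanishes for $t\le L^{-2}$. By \eqref{ident}, on the event
$\{Z\le L^\delta\}$, the solution to $v=G*F(v)$ satisfies
\begin{equation}\label{local}
v=\mathcal W[0]\quad\text{and}\quad|v|\le1\qquad\text{for }t\le t_0+L^{-2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1}\,\textup{(i)}]
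Consider the random times $\mathsf t$ for which $v_{\eps,N}$ converges in probability, uniformly on $[0,\mathsf t]\times\T^2$. This family is closed
under taking maxima. Let $T_\eps$ be its essential supremum, and let $v_\eps$ be the limit on $[0,T_\eps)$. By \eqref{Zconv}, \eqref{Dconv} and
\eqref{local}, we have $T_\eps\ge L^{-2}$ on the event $\{Z_{\eps,\infty}<L^\delta\}$. The tail bound now follows from \eqref{prob}. We set
$u_\eps=\Psi_\eps+h_\eps+v_\eps$.
\end{proof}

\subsection{Convergence over long times}
We first bound the parabolic solutions.

\begin{lemma}\label{Lpar}
For every $\eta>0$ there is $M_0$ such that $\PP(\|v_{0,N}\|_{L^\infty(\M)}>M_0)\le\eta$ for all $N$.
\end{lemma}

\begin{proof}
Divide $[0,T]$ into $O(L^2)$ intervals $[t_j,t_{j+1}]$ of length at most $L^{-2}$. Let $v^j$ solve $(\dt+1-\Delta)v=F(v)$ on $[t_j,t_{j+1}]$ with
$v^j(t_j)=0$. By \eqref{prob} and \eqref{local}, we can choose $L$ independently of $N$ so that $|v^j|\le1$ for all $j$ with probability at least
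$1-\eta$. The nonlinearity is $2\pi/\beta$-periodic. So for each integer $k\ge0$, the function $v^j+2\pi k/\beta$ is a supersolution and
$v^j-2\pi k/\beta$ is a subsolution. The comparison principle gives
\[
\sup_{t_j\le t\le t_{j+1}}\|v_{0,N}(t)\|_{L^\infty}\le\|v_{0,N}(t_j)\|_{L^\infty}+2\pi/\beta+1 ,
\]
and we sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Fix $\eta>0$, and let $M_0$ be as in Lemma~\ref{Lpar}. For $\mathsf p'=(0,N')$, put $\phi'=G_{\le L}*F(v_{\mathsf p'})$. Then $\phi'$ is the convolution of
$v_{\mathsf p'}$ with $(\dt+1-\Delta)G_{\le L}$, whose symbol is
\[
\chi_L(k)\,L^2\vartheta'(L^2t)\,e^{-\mu t}.
\]
The scaled derivatives of this kernel are bounded in $L^1$. Hence $\|\phi'\|_L\le C\|v_{\mathsf p'}\|_{L^\infty}$, with $C$ independent of $L$.

We take $R=CM_0+3$ and $\bar L=L$. We then fix $L$ so large that Proposition~\ref{Psum} applies and that $\PP(Z\ge L^\delta)\le\eta$ whenever
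$\eps\le L^{-1}$. Let $\mathsf p=(\eps,N)$ with $\eps\le L^{-1}$. With probability at least $1-3\eta$, both $Z_{\mathsf p}$ and $Z_{\mathsf p'}$ are less than
$L^\delta$, and $\phi'\in B_L(R-3)$. On this event, \eqref{ident} and uniqueness give
\[
v_{\mathsf p'}=\phi'+\mathcal W_{\mathsf p'}[\phi'],\qquad\phi'=\Phi_{\mathsf p'}[\phi'].
\]

By \eqref{coef} and Cauchy's estimates, $\Phi_{\mathsf p}$ and $\mathcal W_{\mathsf p}$ are Lipschitz on $B_L(R-1)$, with a constant that depends only on $L$.
Define $\phi^0=\phi'$ and $\phi^{j+1}=\Phi_{\mathsf p}[\phi^j]$. As long as $\phi^j\in B_L(R-1)$,
\[
\|\phi^{j+1}-\phi'\|_L\le C_L\|\phi^j-\phi'\|_L+\Delta(\mathsf p,\mathsf p').
\]
The restriction of $\Phi_{\mathsf p}[\phi]$ to $[0,t+L^{-2}]$ depends only on the restriction of $\phi$ to $[0,t]$. So the iteration becomes stationary after
$O(TL^2)$ steps. Thus, if $\Delta(\mathsf p,\mathsf p')\le c_L$, then $\Phi_{\mathsf p}$ has a real fixed point $\phi$ with
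\begin{equation}\label{stab}
\|\phi-\phi'\|_L+\|\mathcal W_{\mathsf p}[\phi]-\mathcal W_{\mathsf p'}[\phi']\|_{L^\infty}\le C_L'\Delta(\mathsf p,\mathsf p')\le1 .
\end{equation}
This argument uses only that $\phi'\in B_L(R-2)$ is a real fixed point of $\Phi_{\mathsf p'}$. By \eqref{ident}, $\phi+\mathcal W_{\mathsf p}[\phi]$ solves \eqref{veq},
and so it equals $v_{\mathsf p}$.

Since $\eta$ is arbitrary, \eqref{Dconv} and \eqref{stab} show that $\|v_{\mathsf p}-v_{\mathsf p'}\|_{L^\infty(\M)}\to0$ in probability as
$\mathsf p,\mathsf p'\to(0,\infty)$. Taking $\eps=0$, we see that $v_{0,N}$ has a limit $v_0$. Hence
\begin{equation}\label{vconv}
v_{\eps,N}\to v_0\quad\text{in probability in }C(\M)
\end{equation}
as $(\eps,N)\to(0,\infty)$ through admissible values.

It remains to treat the linear part. The stochastic convolution with zero data belongs to $C([0,1]\times[0,T];H^{-s})$ as a function of $(\eps,t)$, by
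\cite[Proposition~4.1]{Z1}. The contribution of the data is $E(t,\nabla)X_0+\eps\ft G(t,\nabla)X_1$. It converges in $C([0,T];H^{-s})$ as $\eps\to0$ by dominated
convergence, because $|E|\le1$ and $\eps|\ft G|\les\min(\eps,\jb k^{-1})$. Thus $\bP_N\Psi_\eps+h_\eps\to\Psi_0+h_0$, and the theorem holds with
$u_0=\Psi_0+h_0+v_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}\,\textup{(ii)}]
Here $\theta=0$. By \eqref{vconv}, $T_0=\infty$ almost surely. We keep $\eta$, $R$ and $L$ from the previous proof, and apply \eqref{stab} with
$\mathsf p=(\eps,\infty)$ and with $N'$ large. By \eqref{Dconv}, for every small $\eps$ there is an event of probability at least $1-4\eta$ on which
$Z_{\eps,\infty}<L^\delta$ and $\Phi_{(\eps,\infty)}$ has a real fixed point in $B_L(R-2)$.

We now apply \eqref{stab} again, with this fixed point in place of $\phi'$, with $\mathsf p'=(\eps,\infty)$, and with $\mathsf p=(\eps,N)$. By \eqref{Zconv} and
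\eqref{Dconv}, on this event $v_{\eps,N}$ converges in probability in $C(\M)$ as $N\to\infty$. Hence $\PP(T_\eps\ge T)\ge1-4\eta$ for small $\eps$. Since $T$ and $\eta$
are arbitrary, $T_\eps\to\infty$ in probability. Finally, for every $\eta'>0$,
\[
\PP\big(T_\eps>T,\ \|v_\eps-v_0\|_{L^\infty(\M)}>\eta'\big)
\le\liminf_{N\to\infty}\PP\big(\|v_{\eps,N}-v_0\|_{L^\infty(\M)}>\eta'\big).
\]
By \eqref{vconv}, the right-hand side tends to zero as $\eps\to0$. Together with the convergence of the linear part, this completes the proof.
\end{proof}

\end{document}
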